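# A 3/2-approximation and an asymptotic approximation scheme for unsplittable vehicle routing in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time 3/2-approximation algorithm for unsplittable capacitated vehicle routing in the Euclidean plane. This improves the ratio 2+ε of Grandoni, Mathieu and Zhou, and it is optimal unless P = NP. We also give an asymptotic approximation scheme, and an approximation scheme that exceeds each capacity by at most one small demand.

## 1. Introduction

An instance consists of a depot $O$ at the origin of $\mathbb R^2$ and a set $V$ of $n$ terminals with demands $q(v)\in(0,1]$. Several terminals may share a location. A *tour* is a closed polygonal walk through $O$, together with a set of terminals on it that it *serves*. It is *feasible* if its *load*, the total demand it serves, is at most 1. A feasible solution is a set of feasible tours serving each terminal exactly once. Let $\mathrm{opt}$ be the minimum total length, and let $D=\max_v|v|$.

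**Previous results.** Placing a Partition instance at a single point shows that no ratio below 3/2 is achievable unless P = NP. The algorithm of Friggstad, Mousavi, Rahgoshay and Salavatipour [FMRS] gives 2.694 in the plane. Grandoni, Mathieu and Zhou [GMZ] obtained $2+\varepsilon$, the best ratio we know of, and left the gap to 3/2 open. They also gave a PTAS when all demands are bounded below by a constant. On trees, Mathieu and Zhou [MZ] obtained $3/2+\varepsilon$.

For equal demands in the plane, Sitters [S] gave an approximation scheme with running time $n^{O_\varepsilon(\log\log n)}$. A recent preprint of Friggstad, Grandoni, Mousavi, Ren and Salavatipour [FGMRS] announces a PTAS for Euclidean capacitated vehicle routing. By the hardness above, no PTAS extends to general unsplittable demands.

**New results.**

**Theorem 1.** There is a deterministic polynomial-time algorithm that returns a feasible solution of length at most $\frac32\mathrm{opt}$.

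There is no $\varepsilon$ in this ratio, so it matches the lower bound exactly. The next theorem shows that the lower bound applies only when capacities are exact and $\mathrm{opt}/D$ is bounded. Call a tour *$\varepsilon$-almost feasible* if it is feasible after deleting at most one terminal, of demand at most $\varepsilon$.

**Theorem 2.** For every fixed $\varepsilon\in(0,1)$, one can compute in deterministic polynomial time:

- **(a)** $\varepsilon$-almost feasible tours that serve all terminals and have total length at most $(1+\varepsilon)\mathrm{opt}$;
- **(b)** a feasible solution of length at most $(1+\varepsilon)\mathrm{opt}+CD/\varepsilon$, where $C$ is an absolute constant.

**Outline and credit.** Section 3 gives an approximation scheme for a path cover problem with a constant number of budgets. This is a weighted form of Sitters's general $m$-paths problem. We use Arora's shifted quadtree [A] and Sitters's idea of rounding flows, but we round prefix sums along the boundary of each square, which leaves polynomially many states. We could not consult the text of [FGMRS]. Nothing here depends on it, and we claim no priority for Proposition 5, which may overlap with it.

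Section 4 proves Theorem 2. It combines rings [ACL], linear grouping [FL, GMZ] and tour types with aggregated loads [S] with an exchange argument.

Section 5 is the main new step. It shows that a solution with few tours can be made to tolerate rounding of demands by adding one tour, which costs at most half as much as the solution. The margin below one half is large enough to pay for every approximation error. Section 6 combines the parts.

## 2. Preliminaries

Coordinates and demands are rational. Terminals at $O$ can be served for free, so we assume there are none. We first assume that sums of distances can be compared exactly; the end of Section 6 removes this assumption.

We write $|T|$ for the length of a tour, and also use $T$ for the set it serves. Its *radius* is $r(T)=\max_{v\in T}|v|$, or 0 if it serves nothing. Thus $|T|\ge 2r(T)$.

**Lemma 3** (Altinkemer and Gavish [AG]; stated in this form in [GMZ]). Given a closed walk of length $\ell$ through $O$ and $X\subseteq V$, one can find in polynomial time feasible tours serving $X$ of total length at most $\ell+4\sum_{v\in X}q(v)|v|$.

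The next lemma is Karp's patching argument [K].

**Lemma 4.** For any $\rho\geq 0$, a tour $T$ can be replaced by two tours of total length at most $|T|+21\rho$, one serving its terminals with $|v|\le\rho$ and one serving the others.

*Proof.* We may assume $0<\rho<r(T)$. Cut $T$ at the circle of radius $\rho$. On either side, the pieces together with the circle form a connected graph whose odd-degree vertices lie on the circle. Alternate arcs of total length at most $\pi\rho$ make this graph Eulerian. Join the outer graph to $O$ by a doubled radius, and shortcut both Euler circuits. The added length is at most $(6\pi+2)\rho<21\rho$. ∎

## 3. Path cover with budgets

An instance of *path cover* with $k$ colours consists of:

- a finite multiset $P$ of points in the plane;
- for each colour $\tau$, endpoints $a_\tau,b_\tau$ and a multiplicity $m_\tau\ge1$;
- for each $v\in P$, a set of allowed colours, with a weight $w(v,\tau)\in\mathbb Z_{\ge0}^k$ for each;
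- a budget $W\in\mathbb Z_{\geq0}^k$.

A solution gives each point an allowed colour, with total weight at most $W$ in every coordinate. For each $\tau$, it also gives $m_\tau$ walks from $a_\tau$ to $b_\tau$ that together visit all points of colour $\tau$. Let $L^*$ be the minimum total length. Points and endpoints are called *sites*. Let $N$ bound $|P|+2k+\sum m_\tau$ and all entries of $w$ and $W$.

**Proposition 5.** For fixed $k$ and $\varepsilon$, if a solution exists, one of length at most $(1+\varepsilon)L^*$ can be found deterministically in time polynomial in $N$.

*Proof.* We take $\varepsilon$ small and obtain ratio $1+O(k\varepsilon)$, which suffices.

**Step 1: discretization.** An optimal solution consists of at most $N$ segments between sites. Guess the length $d$ of the longest one. If $d=0$, a point can take colour $\tau$ only if it lies at $a_\tau=b_\tau$, and a table of partial weight sums solves the problem. Otherwise $0<d\le L^*\le Nd$.

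Form clusters by linking sites at distance at most $3Nd$. Translate the clusters into a square of side $O(N^2d)$, keeping them more than $3Nd$ apart. Solutions of length at most $3Nd$ never travel between clusters, so they are unaffected.

Rescale so that $d=N/\varepsilon$, and move each site to the centre of a unit grid square containing it. This changes the length of any shortcut solution by $O(N)=O(\varepsilon L^*)$. We now work with the moved sites. They lie in $[0,2^{h-1}]^2$, where $h=O(\log(N/\varepsilon))$.

Let $B\in[1/\varepsilon,2/\varepsilon)$ be a power of two. The *marks* of a unit square are its centre and the midpoints of the $B$ equal subintervals of each side. A *chord* is a directed segment between two marks of a unit square that are not on the same side. A chord meets grid lines only at its endpoints.

Cut an optimal solution at the grid lines and move each crossing to a nearest mark on the side crossed. A passage through a grid vertex counts as two successive crossings. A segment of length $\ell\geq1$ between centres gives $O(\ell)$ chords, and each crossing adds length at most $1/B$. We obtain multisets $F^\tau$ of chords, with $O(L^*)=O(N^2/\varepsilon)$ chords in all and total length $(1+O(\varepsilon))L^*$.

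For a multiset $H$ of directed segments, let $[H]$ be their union, and let $\partial H(x)$ be the indegree minus the outdegree at $x$. Then $H=F^\tau$ has the following property.

> (∗) $\partial H=m_\tau(\mathbf 1_{b_\tau}-\mathbf 1_{a_\tau})$, and all points of colour $\tau$ lie in the component of $a_\tau$ in $[H]\cup\{a_\tau\}$.

Conversely, any $H$ satisfying (∗) yields the required walks at no greater length. Subdivide it at intersections and sites, and keep the component of $a_\tau$. This component contains $b_\tau$, because $\partial H$ sums to zero on each component. Add $m_\tau$ arcs from $b_\tau$ to $a_\tau$, take an Euler circuit, and delete those arcs.

For a finitely supported integer function $\mu$ with sum zero, let $\|\mu\|$ be the least length of an $H$ with $\partial H=\mu$. An optimal $H$, called a *transport*, is found by minimum-cost flow. The function $\|\cdot\|$ satisfies the triangle inequality.

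**Step 2: the quadtree.** Shift the square $[0,2^h]^2$ by a uniformly random vector in $\{0,-1,\dots,-(2^{h-1}-1)\}^2$, and subdivide it down to unit squares. There are polynomially many squares and shifts.

Let $\lambda\in[h/\varepsilon,2h/\varepsilon)$ be a power of two. Divide the boundary of a square $Q$ of side $2^j$ into closed intervals, called *gates*, of length
$$\delta_Q=\max(1/B,\;2^j/\lambda).$$
There are at most $4\lambda$ gates, and each mark on the boundary lies in exactly one.

Let $F_Q^\tau$ be the chords of $F^\tau$ in $Q$. Let $x_Q$ count the chords in $Q$, of all colours, whose unit square touches the boundary of $Q$. A fixed unit square touches the boundary of its ancestor of side $2^j$ with probability $O(2^{-j})$. Hence some shift satisfies
$$\sum_Q\delta_Qx_Q=O(L^*)\Big(\frac2B+\frac{h+1}{\lambda}\Big)=O(\varepsilon L^*).\tag{1}$$
The algorithm tries all shifts. We analyse this one.

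**Step 3: rounding the boundary flow.** For each $Q$ and $\tau$ we construct, without knowing $F^\tau$, a polynomial-size family $\mathcal M_Q^\tau$ of zero-sum integer functions. It will contain a function $\mu_Q^\tau$ with
$$\|\mu_Q^\tau-\partial F_Q^\tau\|\le4\delta_Qx_Q.\tag{2}$$

Write $\partial F_Q^\tau=e+\beta$, where $e$ is the known restriction of $m_\tau(\mathbf 1_{b_\tau}-\mathbf 1_{a_\tau})$ to $Q$. The function $\beta$ is supported on the boundary of $Q$, and $\sum|\beta|\le2x_Q$. Let $z_1,\dots,z_G$ be the gate endpoints in cyclic order. Move $\beta$ to these points at cost at most $2\delta_Qx_Q$. Let $S_1,\dots,S_G$ be the prefix sums of the resulting values. The last one, $S_G=-\sum e$, is known.

Put $g=\max(1,\lceil2x_Q/G\rceil)$. For $i<G$, replace $S_i$ by $gy_i$, where $y_i=\lfloor S_i/g\rfloor$. Together with $e$, these prefix sums define $\mu_Q^\tau$. The replacement moves at most $g-1$ units between each $z_i$ and $z_{i+1}$. It costs at most $G(g-1)\delta_Q\le2\delta_Qx_Q$, which proves (2).

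With $y_0=0$, we have
$$\sum_{0<i<G}|y_i-y_{i-1}|\le 2x_Q/g+G\le2G.$$
At most $2^G\binom{3G}{G}=2^{O(\lambda)}$ integer sequences satisfy this bound, and $g=O(N^2/\varepsilon)$. Let $\mathcal M_Q^\tau$ consist of the functions given by all such pairs $(g,y)$.

**Step 4: the dynamic program.** A *state* of $Q$ specifies a weight vector $W_Q\le W$ and, for each colour $\tau$:

- a function $\mu\in\mathcal M_Q^\tau$;
- a set of *anchors*, consisting of some gates of $Q$, together with the point $a_\tau$ if $a_\tau\in Q$;
- a partition of the anchors that is noncrossing on the gates.

There are at most $4^G$ noncrossing partitions of $G$ objects. So the number of states is $N^{O(k)}2^{O(k\lambda)}$, which is polynomial.

A *realization* of a state is an allowed colouring of $P\cap Q$ of weight $W_Q$, together with a multiset $H^\tau$ for each colour. We require $\partial H^\tau=\mu$, and the following in $[H^\tau]\cup\{a_\tau\}$:

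1. each block of anchors is contained in one component;
2. each point of $P\cap Q$ of colour $\tau$ lies in the component of some anchor.

For each state we store the shortest realization generated by the following rules.

*Unit squares.* Enumerate the multiplicities, up to $O(N^2/\varepsilon)$, of the $O(kB^2)$ coloured chords. For each colour, add each anchor gate in both directions, and add a transport that corrects the boundary function to $\mu$. Check condition 1. All points lie at the centre, so condition 2 only restricts the usable colours. A table of partial weight sums finds a colouring if one exists.

*Larger squares.* Enumerate realized states of the four children whose weights sum to $W_Q$. For each colour, form a graph on the anchors of $Q$ and of the children. Join two anchors if they intersect or lie in the same block of a child. Accept the combination if, for each colour, every block of $Q$ lies in one component of this graph and every component contains an anchor of $Q$.

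If the combination is accepted, take the union of the four stored realizations. Add each anchor gate of $Q$ in both directions, and add a transport that corrects the boundary function to $\mu$. The acceptance test ensures conditions 1 and 2.

At the root, consider the states in which each colour has $a_\tau$ as its only anchor and $\mu=m_\tau(\mathbf 1_{b_\tau}-\mathbf 1_{a_\tau})$. Their realizations satisfy (∗). We return the shortest.

**Step 5: analysis.** Define the *canonical state* of $Q$ from the optimal colouring and the functions $\mu_Q^\tau$. For colour $\tau$, its anchor gates are the gates meeting $[F_Q^\tau]$. Let $X_Q$ be the union of $[F_Q^\tau]$ and the anchors, and partition the anchors by the components of $X_Q$.

This partition is noncrossing, because disjoint paths in a square cannot join interleaved boundary points. Every component of $X_Q$ contains an anchor. Indeed, a component that meets the boundary of $Q$ contains a gate, and one that does not is the whole connected set $[F^\tau]\cup\{a_\tau\}$. No chord meets the boundary of the root, so the root's canonical state has the form required in Step 4.

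We check that the canonical states of $Q$ and its children $Q_i$ are accepted. Let $Y$ be the union of the following connected pieces: the anchors of $Q$ and the components of the sets $X_{Q_i}$. The set $X_{Q_i}$ meets the boundary of $Q_i$ only in its anchor gates. Hence two different pieces can meet only in anchors of both, and the components of $Y$ correspond to those of the graph in Step 4. Since $X_Q\subseteq Y$, each block of $Q$ lies in one component. Since every piece meets $X_Q$, every component contains an anchor of $Q$.

For each colour, the gates added at $Q$ cost at most $4\delta_Qx_Q$. Since $\partial F_Q^\tau=\sum_i\partial F^\tau_{Q_i}$, inequality (2) bounds the transport at $Q$ by $4\delta_Qx_Q+4\sum_i\delta_{Q_i}x_{Q_i}$. At a unit square we use the chords $F_Q^\tau$, and the transport costs at most $4\delta_Qx_Q$. By induction and (1), the output is longer than $\bigcup_\tau F^\tau$ by at most $O(k\varepsilon L^*)$. ∎

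For the exact ratio 3/2, we need an error proportional only to the excess over straight lines. We use the window decomposition from work on orienteering [B+, GKR].

**Proposition 6.** Suppose $m_\tau=1$ and $a_\tau=O$ for all $\tau$, and put $\Delta=L^*-\sum_\tau|b_\tau|$. For fixed $k$ and $\varepsilon$, a solution of length at most $L^*+\varepsilon\Delta$ can be found in time polynomial in $N$.

*Proof.* For an edge $u\to v$ of an optimal solution, put
$$\xi(u,v)=|u-v|-(|v|-|u|)\ge0.$$
These values sum to $\Delta$. If $|v|<|u|$, the interval $[|v|,|u|]$ has length at most $\xi(u,v)/2$. Take the union of all such intervals and the norms of all sites, and call its components *windows*. Their total width is at most $\Delta/2$.

No edge leads to an earlier window. So the vertices of a path whose norms lie in a given window are consecutive. The subpath they span has length at most the width of the window plus the sum of its $\xi$-values. Thus all edges within windows have total length at most $(k/2+1)\Delta$.

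Process the distinct norms of the sites in increasing order by dynamic programming. A state records the last norm processed, the current site of each path, and the budget spent. Initially every path is at $O$. A transition chooses:

- the next block of consecutive norms;
- the colours active in it, with a first and a last site for each;
- a budget for the block.

Apply Proposition 5 to the points in the block, with the active colours and the chosen endpoints. Add the exact distances from the current sites to the first sites. At the end, require that path $\tau$ is at $b_\tau$ and that the budget spent is at most $W$.

There are polynomially many states and transitions, and each complete sequence gives a solution. The sequence given by the windows has length at most $L^*+\varepsilon(k/2+1)\Delta$. Rescale $\varepsilon$. ∎

## 4. Proof of Theorem 2

In this section, the constants hidden in length bounds are absolute.

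**Lemma 7.** Fix $\varepsilon,\gamma\in(0,1)$. Suppose all terminals lie within distance $R$ of $O$, and some feasible solution has $m$ tours and length $L$. Then one can find in polynomial time $\varepsilon$-almost feasible tours serving all terminals, of total length at most $L+O(\gamma)(L+mR)$.

*Proof.* Call a terminal *big* if its demand exceeds $\varepsilon$, and *small* otherwise. There are at most $m/\varepsilon$ big terminals.

**Rounding big terminals.** Move each big terminal to a nearest vertex of a grid of spacing $\gamma\varepsilon R$. Doing this, and undoing it at the end, costs $O(\gamma mR)$.

At a vertex with $n_z\geq1$ big terminals, number them by nonincreasing demand and put $g=\lceil\gamma\varepsilon n_z\rceil$. Serve the first $g-1$ by private tours. Over all vertices this costs at most $2\gamma mR$. For $i\ge g$, raise the demand of number $i$ to that of number $g\lfloor i/g\rfloor$. It still fits in the place of number $i-g+1$.

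The rounded instance therefore has a solution with at most $m$ tours and length $L'\le L+O(\gamma mR)$, lying within distance $2R$ of $O$. Each vertex has at most $1/(\gamma\varepsilon)$ distinct rounded demands. So the big terminals fall into a constant number of *classes* by location and demand.

**Types.** Cut the tours of this solution into pieces of length at most $R/\gamma$, and close each piece through $O$. There are at most $\gamma L'/R$ cuts, each costing at most $4R$. Discard tours that serve nothing. There remain $m'\le\min(n,\,m+\gamma L'/R)$ tours, each of length at most $5R/\gamma$.

After every $\gamma R$ units of length, let each tour make a detour to a nearest vertex of a grid of spacing $\gamma^3R$. This costs $O(\gamma R)$ per tour. The *stops* of a tour are the depot, these grid vertices, and its big terminals. A *leg* is the part between consecutive stops. It has length at most $3\gamma R$.

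The *type* $\theta$ of a tour is its sequence of stops, with big terminals recorded by class. There are constantly many types. Let $c_\theta\geq0$ be 1 minus the total rounded big demand of the type.

Guess the number $m_\theta$ of tours of each type, subject to each class being used exactly as often as it has members. Define a path cover instance on the small terminals, with one colour of multiplicity $m_\theta$ for each leg of each used type $\theta$. Allow $v$ on such a leg if $q(v)\le c_\theta$ and $v$ is within $3\gamma R$ of the leg's first stop. Its weight is $\lfloor n^2q(v)/c_\theta\rfloor$ in coordinate $\theta$ and zero elsewhere. That coordinate has budget $m_\theta n^2$.

For the correct guess, the tours above give a solution of this instance. Apply Proposition 5 with accuracy $\gamma$, concatenate the walks into $m_\theta$ tours of each type, and assign the big terminals by class. The total small load of type $\theta$ is at most $(m_\theta+1/n)c_\theta$.

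**Balancing.** Fix a type and write $c=c_\theta$. In the rest of the proof, loads count only small terminals. Initially all tours are *unfinished*. We maintain that if $u$ tours are unfinished, their total load is at most $(u+1/n)c$.

Suppose unfinished tours $T$ and $T'$ have loads greater than $c$ and less than $c$, respectively. Consider tours consisting of a prefix of $T$ and a suffix of $T'$, both cut in the same leg. We can pass from $T'$ to $T$ through such tours. In each leg in turn, first lengthen the prefix one terminal at a time, and then shorten the suffix one terminal at a time.

Stop when the load first becomes at least $c$. This happens on adding a small terminal, so the resulting tour is $\varepsilon$-almost feasible. Declare it finished. The unused prefix of $T'$ and suffix of $T$ form an unfinished tour of the same type. Every terminal keeps its colour, and the two new edges have total length at most $12\gamma R$. The invariant is preserved because the finished tour has load at least $c$.

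When no such pair remains, either all unfinished loads are at most $c$, or all are at least $c$. In the first case these tours are feasible. In the second, each load is at most $(1+1/n)c$, and deleting the largest small terminal leaves at most $(1+1/n)(1-1/n)c\le c$.

There are at most $m'$ exchanges in total, so the length is at most $L+O(\gamma)(L+mR)$. Return the shortest result over all guesses. ∎

*Proof of Theorem 2(a).* Let $M=\lceil1/\varepsilon\rceil$. For $i\in\{1,\dots,M\}$, divide the disc of radius $D$ into rings by the circles of radii $2^{-i-jM}D$, $j\ge0$. At most $n$ rings contain terminals.

Use Lemma 4, from the outside inwards, to split each optimal tour $T$ into tours that each serve one ring. Only circles of radius less than $r(T)$ are used. Summed over all $i$, the added length is at most $21\cdot2r(T)\le21|T|$. So for some $i$ the split solution has length at most $(1+21\varepsilon)\mathrm{opt}$. We try every $i$.

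In a ring of outer radius $R$, every terminal has norm at least $2^{-M}R$. If the split solution has $m$ nonempty tours of total length $L$ in this ring, then $mR\le2^ML$. Apply Lemma 7 to each ring with $\gamma=\varepsilon2^{-M}$. The total length is $(1+O(\varepsilon))\mathrm{opt}$. Rescale $\varepsilon$. ∎

*Proof of Theorem 2(b).* Make the tours from (a) feasible by deleting at most one terminal, of demand at most $\varepsilon$, from each. The deleted set $X$ satisfies $\sum_{v\in X}2|v|\le(1+\varepsilon)\mathrm{opt}$.

Draw $M=\lceil1/\varepsilon\rceil$ equally spaced segments of length $D$ from $O$. Each $v\in X$ is within $\pi|v|/M$ of one of them. Thus $X\cup\{O\}$ has a Steiner tree, and hence a minimum spanning tree, of length $O(D/\varepsilon+\varepsilon\,\mathrm{opt})$. Double the spanning tree and apply Lemma 3. This serves $X$ at cost $O(D/\varepsilon+\varepsilon\,\mathrm{opt})$. Rescale $\varepsilon$. ∎

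## 5. Solutions with few tours

Consider a solution with tours $T_1,T_2,\dots$, radii $r_1\ge r_2\ge\cdots$ and total length $L$. Pad it with empty tours as needed. Define its *margin* by
$$\sigma=L-4r_2-4r_4=\sum_t(|T_t|-2r_t)+2(r_1-r_2)+2(r_3-r_4)+2\sum_{t\ge5}r_t.\tag{3}$$
All terms on the right are nonnegative.

**Proposition 8.** For every fixed $K\geq4$ there is a polynomial-time algorithm with the following guarantee. If some feasible solution has at most $K$ tours, length $L$ and margin $\sigma$, the algorithm returns a feasible solution of length at most $\frac32L-\sigma/4000$.

Throughout this section, $\delta=10^{-5}$, and "bounded" means bounded by a function of $K$.

### 5.1 Solutions that can be searched for

Number the terminals $1,\dots,n$ by nonincreasing demand, and write $[i]=\{1,\dots,i\}$. The *basic* subsets of $V$ are the singletons, the prefixes $[i]$, and the sets
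$$\{v:|v-p|\le x\},\qquad\{v:|v|+|v-p|\le x\}\qquad(p\in V\cup\{O\},\ x\in\mathbb R).$$
There are $O(n^2)$ basic sets. A set is *$\kappa$-simple* if it is a Boolean combination of at most $\kappa$ basic sets. For fixed $\kappa$, these sets can be listed in polynomial time.

A feasible solution $T_0',T'_1,\dots,T'_K$ is *$\kappa$-structured* if $T_0'$ serves at most $\kappa$ terminals and each $t\ge1$ has an index $i_t$ such that:

- $T'_t\cap[i_t]$ is $\kappa$-simple;
- either $i_t=n$, or the load of $T'_t$ is at most $1-q(i_t)$.

**Lemma 9.** For fixed $K$ and $\kappa$ there is a polynomial-time algorithm with the following guarantee. For every $\kappa$-structured solution, and all points $p_t\in V\cup\{O\}$ on the walks $T'_t$, it returns a feasible solution of length at most
$$\sum_{t=0}^K|T'_t|+\delta\sum_{t=1}^K\big(|T'_t|-2|p_t|\big).$$

*Proof.* Guess the set $X$ served by $T'_0$, and find its shortest tour by enumeration. For each $t\ge1$, guess $i_t$, $p_t$ and $J_t=T'_t\cap[i_t]$. Reject guesses with $q(X)>1$ or some $q(J_t)>1$.

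Define a path cover instance on $V\setminus X$. For each $t$ it has two colours, both from $O$ to $p_t$ with multiplicity one. On these colours allow:

- each $v\in J_t$, with weight zero;
- each $v>i_t$, with weight $\lceil nq(v)/q(i_t)\rceil\le n$ in coordinate $t$ and zero elsewhere.

The budget in coordinate $t$ is
$$W_t=\min\big(n^2,\ \lfloor n(1-q(J_t))/q(i_t)\rfloor\big).$$
In any solution, the two paths for $t$ form a tour of load at most $q(J_t)+W_tq(i_t)/n\le1$.

For the correct guess, $T'_t$ respects its budget. If $i_t=n$, its weight is zero. Otherwise its weight is an integer that is at most $n^2$ and at most
$$\frac{n\,(1-q(i_t)-q(J_t))}{q(i_t)}+n=\frac{n(1-q(J_t))}{q(i_t)}.$$
Apply Proposition 6 with accuracy $\delta$, and return the shortest result over all guesses. ∎

Now fix a solution $T_1,\dots,T_K$ as in Proposition 8. We convert it into a cheap structured solution. This is purely an existence argument; the algorithm is that of Lemma 9.

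### 5.2 Main pairs and cells

Let $p_t$ be a farthest terminal of $T_t$, or $O$ if the tour is empty. Put
$$E_t=\{v\in V:\ |v|+|v-p_t|\le|T_t|-r_t\}.$$
Then $T_t\subseteq E_t$ by the triangle inequality.

Call the solution *separated* if $\{1,2,3,4\}$ can be split into two pairs such that, whenever $t$ and $u$ lie in different pairs, every $v\in E_t\cap E_u$ has $|v|\le8\sigma$.

- If the solution is separated, fix such a split, call its two pairs *main*, and put $s=\sigma$.
- Otherwise, let $\{1,2\}$ be the only main pair, and put $s=\sigma+4r_4=L-4r_2$.

For a main pair $\Pi$, let $\rho_\Pi$ be the smaller of its two radii. In both cases $s\ge\sigma$, and (3) gives
$$\sum_t(|T_t|-2r_t)\le s,\qquad\sum_{t\text{ in no main pair}}2r_t\le s,\qquad\sum_\Pi2\rho_\Pi\le\frac{L-s}2.\tag{4}$$

Let $U$ be the set of terminals within distance $81s$ of one of $O,p_1,\dots,p_4$. Put $\delta'=\delta\,2^{-K-3}$. Cover $U$ by a bounded number of discs of radius $\delta's/2$ centred at terminals. This is also possible when $s=0$.

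Partition $V$ into *cells* according to membership in these discs, in the sets $E_t$, and in $\{v:|v|\le8s\}$. There are boundedly many cells, and each is $\kappa$-simple for a bounded $\kappa$.

A cell is *small* if it meets $U$, and *large* otherwise. Small cells have diameter at most $\delta's$. A cell is *far* if its terminals have norm greater than $8s$. Every large cell is far.

**Lemma 10.** Suppose a cell $Z$ contains terminals of two different tours $T_t$ and $T_u$. Then $Z\subseteq E_t\cap E_u$. If $Z$ is far, then $\Pi=\{t,u\}$ is a main pair, and any two terminals of $Z$ lie on a closed walk through $O$ of length at most

- $2\rho_\Pi+s$, if $Z$ is small;
- $2\rho_\Pi-76s$, if $Z$ is large.

*Proof.* The inclusion follows from the definition of cells. Suppose $Z$ is far. Tours in no main pair have radius at most $s/2$, and separation rules out tours from different main pairs. So $\{t,u\}$ is a main pair. Say $r_u=\rho_\Pi=\rho$.

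If $Z$ is small, travel to a terminal of $T_u\cap Z$, make a loop through the two given terminals, and return. The length is at most $2\rho+3\delta's$.

Suppose $Z$ is large. For $v\in Z$, put $y=\rho-|v|$. Since $v\in E_u\setminus U$, we have $81s<|v-p_u|\le y+s$, so $y>80s$. Let $z$ be the point of the segment $Op_u$ with $|z|=\rho-40s$. Then $y'=|z|-|v|\ge y/2$. With $\alpha$ the angle at $O$ between $v$ and $p_u$, the law of cosines gives
$$
\begin{aligned}
|v-z|^2-y'^2&=2|v||z|(1-\cos\alpha)\le2|v|\rho(1-\cos\alpha)\\
&=|v-p_u|^2-y^2\le2ys+s^2\le4y's+4s^2.
\end{aligned}
$$
Hence $|v-z|\le y'+2s$, that is, $|v|+|v-z|\le\rho-38s$. For $v,v'\in Z$, the walk $O,v,z,v',O$ has the claimed length. ∎

### 5.3 The scan

Terminals of demand greater than $2^{-K-2}$ form a prefix of bounded size, because the total demand is at most $K$. Skip this prefix and read the remaining terminals in order, dividing them into *phases*. Initially every tour is *rigid*. Put $M_j=2^{K+1-j}$.

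Phase $j$ ends as soon as there are a cell $Z$ and distinct tours $T_t,T_u$ such that:

- $T_t$ is rigid;
- each of the two tours has at least $M_j$ terminals in $Z$ that were read in this phase.

Choose one such triple $(Z,t,u)$ and call it *event $j$*. Each rigid tour of the event becomes *flexible*, and its index ($i_t$ or $i_u$) is set to the last terminal read. The next phase then begins. The last phase may end without an event, and tours that remain rigid get $i_t=n$. There are at most $K$ events. The scan always refers to the original tours.

**Lemma 11.** Each set $T_t\cap[i_t]$ is $\kappa$-simple for a bounded $\kappa$.

*Proof.* The prefix $[i_t]$ consists of the skipped terminals and at most $K+1$ phases during which $T_t$ was rigid. Let $I$ be one such phase, say phase $j$, without its last terminal. No event occurred while reading $I$. So for each cell $Z$, either $T_t$ has fewer than $M_j$ terminals in $I\cap Z$, or every other tour does. Thus $T_t\cap I\cap Z$ either has bounded size, or is $I\cap Z$ minus a set of bounded size. Take the union over phases and cells, and add the boundedly many remaining terminals as singletons. ∎

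### 5.4 The extra tour

We construct a $\kappa$-structured solution, for a bounded $\kappa$, in which each walk $T'_t$ passes through $p_t$ and
$$\sum_{t\ge1}|T'_t|\le L+\delta s,\qquad|T'_0|\le\frac L2-\frac{s}{3120}+\delta s.\tag{5}$$

Terminals moved at an event are always chosen from that event's cell and phase. A tour that gives up terminals keeps its walk. In both cases below, $T'_0$ receives at most $2^{K+2}$ terminals, each of demand at most $2^{-K-2}$, so it is feasible.

**Case 1: some event occurs in a large cell.** Whenever a tour $T_t$ becomes flexible, move one of its terminals to $T'_0$. This terminal has demand at least $q(i_t)$. By Lemma 11, the result is structured.

Build $T'_0$ by concatenating closed walks through $O$. Serve each terminal taken from a cell that is not far by its own round trip. Each tour gives up at most one terminal. So these trips cost at most $4\cdot16s$ for tours in main pairs, and at most $s$ for the other tours, by (4).

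An event in a far cell involves a main pair. Each pair has at most one such event, since both its tours are flexible afterwards. Serve these terminals by the walks of Lemma 10. There are at most two such events, and at least one is in a large cell. Therefore
$$|T'_0|\le65s+\sum_\Pi2\rho_\Pi+s-76s\le\frac{L-s}2,$$
which proves (5).

**Case 2: all events occur in small cells.** Treat event $j$, with triple $(Z,t,u)$, as follows.

- If both tours were rigid, each gives $M_j$ terminals to $T'_0$. Call this a *matching event*.
- If $T_u$ was already flexible, $T_t$ gives $M_j$ terminals to $T_u$. They are served by detours from a terminal of $T_u$ in $Z$.

A tour $T_t$ that becomes flexible at event $j$ loses $M_j$ terminals, each of demand at least $q(i_t)$. Later it receives at most $\sum_{j<j'\le K}M_{j'}\le M_j-1$ terminals. These lie outside $[i_t]$, so each has demand at most $q(i_t)$. Its final load is therefore at most $1-q(i_t)$. Tours that remain rigid are unchanged. By Lemma 11, the result is structured. The detours cost at most $2^{K+1}\cdot2\delta's\le\delta s$.

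For each matching event, choose a terminal in its cell that belongs to the tour of smaller radius. Order these terminals so that $|w_1|\ge|w_2|\ge\cdots$. Matching events involve disjoint pairs of tours, so
$$|w_i|\le r_{2i}.$$
Let $\ell$ be the length of a shortest closed walk through $O$ and all the $w_i$. Adding detours within cells gives $|T'_0|\le\ell+2^{K+2}\cdot2\delta's=\ell+\delta s$. It remains to show that $\ell\le L/2-s/3120$.

If $|w|\ge|w'|$ and their angle at $O$ is at most $120^\circ$, then
$$|w-w'|^2\le|w|^2+|w||w'|+|w'|^2\le\big(|w|+\tfrac34|w'|\big)^2.$$
So merging the round trips to $w$ and $w'$ saves at least $|w'|/4$.

Each triple $w_{3i-2},w_{3i-1},w_{3i}$ contains two points at angle at most $120^\circ$. Merging one such pair in every complete triple saves at least $\frac14\sum_i|w_{3i}|\ge\frac1{12}\sum_{i\ge3}|w_i|$. By (3), we have $\sum_{i\ge3}r_{2i}\le\frac12\sum_{t\ge5}r_t\le\sigma/4$. Hence
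$$\ell\le2r_2+2r_4+\frac{23}{12}\cdot\frac\sigma4=\frac L2-\frac\sigma{48}.$$
If the solution is separated, or if $r_4\le16\sigma$, then $s\le65\sigma$ and we are done.

Suppose instead that it is not separated and $r_4>16\sigma$. Then $s\le5r_4$, so it suffices to prove $\ell\le L/2-r_4/8$. Note that $2\sum_ir_{2i}\le\sum_tr_t\le L/2$. If $w_2$ does not exist, or $|w_2|\le r_4/2$, separate round trips give $\ell\le L/2-r_4$.

Otherwise $|w_1|\ge|w_2|>8\sigma\ge r_5$. The pairs of tours belonging to $w_1$ and $w_2$ therefore partition $\{1,2,3,4\}$. Since the solution is not separated, there are $t$ in the first pair, $u$ in the second, and $v\in E_t\cap E_u$ with $|v|>8\sigma$. By Lemma 10, $w_1\in E_t$ and $w_2\in E_u$.

If $x\in E_t$ makes an angle $\alpha$ with $p_t$ at $O$, then
$$\sigma\ge|T_t|-2r_t\ge|x|+|x-p_t|-r_t\ge|x|(1-\cos\alpha).$$
For $|x|>8\sigma$ this gives $\cos\alpha>7/8$, so $\alpha<30^\circ$. The same holds for $E_u$ and $p_u$. Thus consecutive directions in the sequence $w_1,p_t,v,p_u,w_2$ differ by less than $30^\circ$, and the angle between $w_1$ and $w_2$ is less than $120^\circ$. Merging their round trips saves at least $|w_2|/4\ge r_4/8$. This completes the proof of (5).

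*Proof of Proposition 8.* By (4) and (5), $\sum_{t\ge1}(|T'_t|-2|p_t|)\le2s$. Lemma 9 therefore returns a feasible solution of length at most
$$\frac32L-\frac s{3120}+4\delta s\le\frac32L-\frac{s}{4000}\le\frac32L-\frac\sigma{4000}.\qquad∎$$

## 6. Proof of Theorem 1

Put $c=1/4000$. By Theorem 2(b), there is an absolute constant $C_1$ such that length $\frac54\mathrm{opt}+C_1D$ is achievable on every instance. Put $\varepsilon_0=c/(64+2C_1)$, and choose an absolute constant $K$ with $\sum_{k=5}^K1/k\ge1/\varepsilon_0$.

**Algorithm.** For each $\rho\in\{0\}\cup\{|v|:v\in V\}$:

1. Serve the terminals with $|v|\le\rho$ using Theorem 2(b) with $\varepsilon=1/4$.
2. Serve the others using Proposition 8 with parameter $K$. If it finds no solution, skip this $\rho$.

Return the shortest solution found. Every candidate is feasible, and the running time is polynomial.

**Analysis.** Take an optimal solution, with radii $r_1\ge r_2\ge\cdots$ and margin $\sigma$. By (3), $\sum_{k\ge5}r_k\le\sigma/2$. Hence some $k\in\{5,\dots,K\}$ satisfies $kr_k\le\varepsilon_0\sigma$. Consider $\rho=r_k$.

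Fewer than $k$ tours have radius greater than $\rho$. Split them by Lemma 4. This gives feasible solutions of the inner and outer instances whose lengths satisfy
$$L_{\rm in}+L_{\rm out}\le\mathrm{opt}+21\varepsilon_0\sigma.$$
The outer solution has fewer than $K$ tours, and its margin is at least $L_{\rm out}-4r_2-4r_4$. The candidate for this $\rho$ therefore has length at most
$$
\begin{aligned}
&\tfrac54L_{\rm in}+C_1\rho+\tfrac32L_{\rm out}-c\,(L_{\rm out}-4r_2-4r_4)\\
&\qquad\le(\tfrac32-c)(\mathrm{opt}+21\varepsilon_0\sigma)+c\,(\mathrm{opt}-\sigma)+C_1\varepsilon_0\sigma\\
&\qquad\le\tfrac32\mathrm{opt}-c\sigma+(32+C_1)\varepsilon_0\sigma\\
&\qquad=\tfrac32\mathrm{opt}-\tfrac c2\sigma\ \le\ \tfrac32\mathrm{opt}.\qquad∎
\end{aligned}
$$

**Finite precision.** Grid spacings can be chosen rational, and geometric predicates of constant size can be decided exactly. Otherwise the algorithm uses irrational numbers only to compare lengths. So for any prescribed $\eta=2^{-\mathrm{poly}}$, polynomially many bits give a feasible solution $S$ with $|S|\le\frac32\mathrm{opt}-c\sigma/2+\eta$.

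By (3) and the decomposition into $\xi$-values in Proposition 6, $\sigma$ is a sum of nonnegative terms, each involving at most three square roots of rationals of polynomial size. Thus either $\sigma=0$ or $\sigma\ge2^{-\mathrm{poly}}$. Choose $\eta$ so that $c\sigma/2\ge3\eta$ in the second case.

If $\sigma=0$, each optimal tour stays on one ray from $O$. We therefore compute a second solution $S'$ by solving each ray separately. Each ray instance scales to an integer instance on a line. There all lengths are integers, so an additive error below $1/2$ disappears. Hence $|S'|\le\frac32\mathrm{opt}$ when $\sigma=0$.

Estimate $|S'|-|S|$ to within $\eta$. If the estimate exceeds $\eta$, output $S$, which is then the shorter solution. Otherwise output $S'$, which then satisfies $|S'|\le|S|+2\eta$. Whether or not $\sigma=0$, the output has length at most $\frac32\mathrm{opt}$.
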